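\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Ks}{\mathscr{K}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\dfr}{\mathfrak{d}}
\newcommand{\cfr}{\mathfrak{c}}
\newcommand{\sm}{\mathrm{sm}}
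\newcommand{\st}{\mathrm{s}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{Manin's conjecture for all forms of the Segre cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11G35, 14G05, 14L24)}

\begin{abstract}
  We prove Manin's conjecture, including the leading constant and
  equidistribution, for all cubic threefolds with ten nodes over all number
  fields. More generally, we treat the twists of $(\PP^1)^n/\!/\PGL_2$ by
  arbitrary \'etale algebras of even degree $n\ge 6$. The rational points on
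  these singular Fano varieties come from a family of torsors that is indexed
  by conics and is infinite in general. The main step is a bound for their
  contributions that is uniform in the conic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Manin's conjecture}

Let $X$ be a Fano variety with Gorenstein terminal singularities over a number
field $K$, let $X^\sm$ be its smooth locus, and let $H$ be an anticanonical
height. If $X(K)$ is Zariski dense, the conjectures of Manin, Batyrev, Peyre
and Tschinkel \cite{FMT,BM,Peyre,BT} predict that
\begin{equation}\label{eq:manin}
  N_{U,H}(B):=|\{x\in U(K): H(x)\le B\}|\sim c_{X,H}\,B(\log B)^{\rho-1},
\end{equation}
where $\rho$ is the rank of $\Pic(X^\sm)$ and $U$ is a suitable open subset.
(In general, a thin set must be removed. This will not be necessary here.)

A classical test case is the \emph{Segre cubic}
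\begin{equation}\label{eq:segre}
  x_1+\dots+x_6=x_1^3+\dots+x_6^3=0.
\end{equation}
Over an algebraically closed field of characteristic zero, it is the only cubic
threefold with ten nodes \cite{Dolgachev}. For \eqref{eq:segre} over $\QQ$,
Vaughan and Wooley \cite{VW} found the order of magnitude of the counting
function, and de la Bret\`eche \cite{BretecheSegre} proved \eqref{eq:manin}. We
know of no asymptotic formula in the literature for a nonsplit form. Since the
automorphism group is finite, the results on equivariant compactifications
(see \cite{TTT} and its references) do not apply.

The Segre cubic is the quotient $(\PP^1)^6/\!/\PGL_2$. For five points, the
analogous quotient is the smooth quintic del Pezzo surface. Results in that
case include \cite{BretecheDP5,BD} for the split form and \cite{BF,HBL} for
certain nonsplit forms with a conic bundle structure.

\subsection{Points on conics}

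Let $n\ge6$ be even, and let $E=E_1\times\dots\times E_r$ be an \'etale
$K$-algebra of degree $n$, with fields $E_i$. Twisting the symmetric quotient
$(\PP^1)^n/\!/\PGL_2$ by the Galois action on the $n$ homomorphisms
$E\to\Kbar$ gives a Fano variety $X_E$ of dimension $n-3$ with isolated
terminal singularities and $\rho=r$. Let $U\subset X_E$ be the open subset
where the $n$ points are distinct.

The birational geometry of these varieties is studied in \cite{FR,HTZ}, and for
$n=6$ in \cite{Avilov}. They need not be rational. For example, it follows from
\cite[Theorem~1]{HTZ} that $X_E$ is not stably rational over $K$ if $E$ has
Galois group $S_n$.

A point $x\in U(K)$ is a conic $C$ over $K$ together with an embedding
$\operatorname{Spec}E\hookrightarrow C$, up to isomorphism. The class of $C$ is
the value at $x$ of an element $b\in\Br(X_E^\sm)$. On a proper variety, a Brauer
class takes only finitely many values at rational points. But $b$ need not
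extend to a desingularization of $X_E$, and for a general $E$ infinitely many
conics occur. This is the main difficulty of the counting problem.

\subsection{Our results}

Write $X=X_E$ and $X(\Ad)=\prod_vX(K_v)$. Let $X(\Ad)^b$ be the set of all
$(x_v)\in\prod_vU(K_v)$ such that $b(x_v)=0$ for almost all $v$ and
$\sum_v\inv_vb(x_v)=0$.

\begin{theorem}\label{thm:main}
  Let $K$ be a number field, and let $E$ be an \'etale $K$-algebra of even
  degree $n\ge6$ with $r$ field factors, $s$ of which are equal to $K$. Let $H$
  and $\tau$ be the height and the Tamagawa measure defined by any adelic metric
  on the anticanonical bundle of $X=X_E$. Put
  \begin{equation*}
    c_0:=\frac{1}{2^{r-1}(r-1)!}\left(1+\frac{s}{n-2}\right).
  \end{equation*}
  Then $\tau(X(\Ad)^b)>0$, and as $B\to\infty$,
  \begin{equation*}
    N_{U,H}(B)\sim c_0\,\tau(X(\Ad)^b)\,B(\log B)^{r-1}.
  \end{equation*}
  More generally, every continuous function $f\colon X(\Ad)\to\RR$ satisfies
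  \begin{equation*}
    \lim_{B\to\infty}\frac{1}{B(\log B)^{r-1}}
    \sum_{\substack{x\in U(K)\\H(x)\le B}}f(x)=c_0\int_{X(\Ad)^b}f\dd\tau.
  \end{equation*}
\end{theorem}

The measure $\tau$ is defined in Section~\ref{sec:measures}. We verify in
Section~\ref{sec:constant} that the exponent of $\log B$ and the constant are
the predicted ones.

The automorphism group of the Segre cubic is $S_6$, which permutes the six
points. Hence all its forms are of the shape $X_E$. The anticanonical bundle is
$\OO(2)$, and $U$ is the complement of the fifteen planes.

\begin{cor}
  Manin's conjecture holds for every cubic threefold $X\subset\PP^4_K$ with ten
  nodes over $\Kbar$. In particular, the number of $K$-points of Weil height at
  most $P$ outside the planes of $X_{\Kbar}$ is asymptotic to
  $cP^2(\log P)^{\rho-1}$, where $c>0$ and $\rho$ is the rank of the divisor
  class group of $X$.
\end{cor}

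\begin{example}
  Let $F/\QQ$ be a sextic field with Galois group $A_6$ or $S_6$. By a theorem
  of Joubert (see \cite{Kraft}), $F$ has a generator $\xi$ with
  $\Tr(\xi)=\Tr(\xi^3)=0$. These equations define a form of \eqref{eq:segre}.
  The algebra $E$ arises from $F$ through an outer automorphism of $S_6$, so it
  is a field. The planes are permuted transitively and contain no rational
  point. Therefore, the number of primitive $\xi\in\OO_F$ with
  $\Tr(\xi)=\Tr(\xi^3)=0$ whose conjugates have absolute value at most $P$ is
  asymptotic to $c_FP^2$, with $c_F>0$.
\end{example}

\subsection{Strategy of proof}

For each conic $C$, an open subset of the Weil restriction $Y=R_{E/K}(C_E)$ is
a torsor over $X^\sm$ under $G=\Aut(C)$. We describe these torsors and their
metrics in Section~\ref{sec:torsors}. In Section~\ref{sec:parameterization}, we
compare the height on $X$ with the heights on $Y$ twisted by $g\in G(\Ad)$. The
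comparison of heights on a quotient with minimal heights on orbits goes back to
Burnol \cite{Burnol}, and the use of Tamagawa measures on torsors to Salberger
\cite{Salberger}.

In Section~\ref{sec:fixed}, we fix $C$. We count points on $Y$ by Schanuel's
method \cite{Schanuel} and Ekedahl's sieve \cite{Ekedahl,Poonen}, and we average
over $G(\Ad)/G(K)$, in the manner of Weil \cite{Weil} and Bhargava
\cite{Bhargava}. The cusp produces the term $s/(n-2)$ in $c_0$.

The summation over $C$ takes place in Section~\ref{sec:conics}. Let $\delta$ be
the norm of the discriminant of $C$. Counting lattice points is efficient only
for $\delta\le B^{2/n}$, and larger discriminants must be considered. To deal
with them, we use Hecke correspondences to turn each point of small height into
many points of larger height, where the lattice point bound is sharp. For
$n\ge8$, this shows that $C$ contributes $O(\delta^{-5/4}B(\log B)^{r-1})$,
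which is summable.

For $n=6$, there is an additional term $O(\delta^\epsilon B^{1/3})$, which is
acceptable only for $\delta$ somewhat smaller than $B^{2/3}$. In the remaining
range, our points are congruent to nodes modulo a large ideal. A determinant
argument with an auxiliary prime, as in \cite{HB}, places them on few lines,
and we show that none of these lines lies on $X$.

\subsection{Notation}

We put $d=[K:\QQ]$, $m=n/2$, $n_i=[E_i:K]$ and $\Ls(B)=B(\log B)^{r-1}$, and
we assume $B\ge3$. The ring of adeles of $K$ is $\Ad$. The absolute values
$|\cdot|_v$ are normalized so that the product formula holds, and are extended
to algebraic extensions of $K_v$. For finite $v$, we write $\OO_v$, $\varpi_v$
and $\FF_v$ for the valuation ring, a uniformizer and the residue field, and
$q_v=|\FF_v|$. The Haar measures on the $K_v$ give volume $1$ to every $\OO_v$
and to $\Ad/K$.

An adelic metric on a line bundle consists of continuous $v$-adic metrics that
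come from a model for almost all $v$. The height of a rational point is
$\prod_v\|\eta\|_v^{-1}$, for any nonzero vector $\eta$ in its fiber.

Implied constants may depend on $K$, $E$, the metric on $X$ and an arbitrarily
small $\epsilon>0$. They may depend on the conic $C$ only in
Section~\ref{sec:fixed}.

\section{The varieties and their torsors}\label{sec:torsors}

This section collects the geometry of $X$ and of its torsors, and fixes the
metrics and measures.

\subsection{The varieties}\label{sec:varieties}

Let $\Sigma=\Hom_K(E,\Kbar)$. We use the following classical facts about
$M=(\PP^1)^\Sigma/\!/\PGL_2$; see \cite[Chapters~I, II]{DO} and
\cite[\S2]{HTZ}.

A tuple $y=(y_\sigma)$ is semistable if at most $m$ of its points coincide, and
stable if at most $m-1$ coincide. Let $\tilde y_\sigma$ be homogeneous
coordinates of $y_\sigma$. For a partition $\mu$ of $\Sigma$ into ordered
pairs, let
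\begin{equation*}
  P_\mu(\tilde y)=\prod_{(\sigma,\sigma')\in\mu}
  \det(\tilde y_\sigma,\tilde y_{\sigma'}).
\end{equation*}
In any characteristic, $y$ is semistable if and only if some $P_\mu$ is nonzero
at $y$. The $P_\mu$ define a projective embedding of $M$. The stable tuples
form a $\PGL_2$-torsor over $M^\sm$. The other semistable tuples map to the
$\frac12\binom nm$ singular points.

At a singular point, Luna's slice is the representation of the multiplicative
group with weights $1$ and $-1$, each of multiplicity $m-1$. So $M$ is
\'etale locally the cone over $\PP^{m-2}\times\PP^{m-2}$. Blowing up the
singular points resolves them, with discrepancy $m-2\ge1$.

The tuples that are not stable have codimension $m-1\ge2$. Hence line bundles
on $M^\sm$ correspond to $\PGL_2$-linearized line bundles on $(\PP^1)^\Sigma$,
and
\begin{equation}\label{eq:pic}
  \Pic(M^\sm)=\Big\{(a_\sigma)\in\ZZ^\Sigma:
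  \sum_\sigma a_\sigma\text{ is even}\Big\}.
\end{equation}
The anticanonical class is $(2,\dots,2)$, which is the class of $\OO(2)$.

The permutations of $\Sigma$ act linearly on the span of the $P_\mu$.
Therefore, the embedding descends to the twist $X$, and
$\omega_X^{-1}\cong\OO(2)$. For $n=6$, it realizes $X$ as a cubic in $\PP^4_K$.

\subsection{The torsors}

Let $C$ be a smooth conic over a field $F\supset K$, and let $G=\Aut(C)$. Put
\begin{equation*}
  Y_i=R_{E_i\otimes F/F}(C_{E_i\otimes F}),\qquad Y=Y_1\times\dots\times Y_r.
\end{equation*}
The geometric points of $Y$ are tuples $(y_\sigma)\in C^\Sigma$. Let
$Y^\circ\subset Y^\st\subset Y^\sst$ be the loci of distinct, stable and
semistable tuples. The quotient morphism $\pi\colon Y^\sst\to X_F$ restricts to
a $G$-torsor $Y^\st\to X^\sm_F$, and $Y^\circ=\pi^{-1}(U)$.

These torsors are the twists of the one for $C=\PP^1$ by the classes in
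$H^1(F,\PGL_2)$. Let $b\in\Br(X^\sm)$ be the class of the conic bundle
associated with the torsor for $C=\PP^1$. Then $x\in X^\sm(F)$ lifts to
$Y^\st(F)$ if and only if $b(x)=[C]$. In that case, $G(F)$ acts simply
transitively on its lifts.

Fix a generator of the invariant $3$-forms on $\PGL_2$ over $\ZZ$. It is
invariant under conjugation, so it defines an invariant form on every $G$.
Using this form and a fixed basis of $\det_KE_i$ for each $i$, we obtain
$G$-equivariant identifications
\begin{equation}\label{eq:identifications}
  \pi^*\omega_X^{-1}\cong\omega_Y^{-1}\cong\bigotimes_{\sigma\in\Sigma}T_\sigma,
\end{equation}
where $T_\sigma$ is the tangent bundle of the factor $\sigma$. The first one
extends from $Y^\st$ to $Y^\sst$, since the complement has codimension at least
$2$. Both are compatible with base change and with isomorphisms of conics.

\subsection{Metrics}\label{sec:metrics}

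Let $S_0$ be a sufficiently large finite set of places, containing the
archimedean places, those above $2$ and those ramified in $E$. We assume that,
away from $S_0$, the variety $X$ has a projective model $\XX$ that induces the
given metric. We also assume that the resolution of $X$ and, for $C=\PP^1$, the
torsor over $\XX^\sm$ and the identifications above extend to the models.

By Lang's theorem and Hensel's lemma, every $x\in\XX^\sm(\OO_v)$ with
$v\notin S_0$ lifts to a tuple on $\PP^1$ with stable reduction. This lift is
unique up to $\PGL_2(\OO_v)$. In particular,
\begin{equation}\label{eq:reduction}
  \text{if $v\notin S_0$ and $b(x)\ne0$ in $\Br K_v$, then $x$ reduces to a
  singular point.}
\end{equation}

There are at most two conics over $K_v$. On the tangent bundle of each, we fix
a Galois invariant metric, over a finite Galois extension of $K_v$ that splits
$E$. On $\PP^1$ with coordinate $z$, we take the \emph{standard metric}
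$\|\partial_z\|_v=\max\{1,|z|_v\}^{-2}$. On the nonsplit conic, we take any
continuous metric if $v\in S_0$.

For $v\notin S_0$, the nonsplit conic has a coordinate $z$ over the unramified
quadratic extension such that $z(\Fr p)=\varpi_v/\Fr(z(p))$ for every
unramified point $p$, where $\Fr$ is the Frobenius. We put
\begin{equation}\label{eq:metric}
  \|\partial_z\|_v=|\varpi_v|_v^{1/2}\max\{|\varpi_v|_v^{1/2},|z|_v\}^{-2}.
\end{equation}
This is the standard metric for the coordinate $z/\sqrt{\varpi_v}$, and it is
Galois invariant. An unramified point is of \emph{type I} if $|z|_v\ge1$, and
of \emph{type II} if $|z|_v\le|\varpi_v|_v$. The Frobenius exchanges the types.
Hence, in every element of $Y_i(K_v)$, exactly half of the points are of each
type.

By \eqref{eq:identifications}, we obtain metrics on $\omega_{Y_i}^{-1}$ and
$\omega_Y^{-1}$. For $y\in Y^\sst(K_v)$ and a nonzero vector $\eta$ in the fiber
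at $y$, let
\begin{equation*}
  \lambda_v(y)=\|\eta\|_{X,v}/\|\eta\|_{Y,v}.
\end{equation*}
This is a positive continuous function. For $g\in G(K_v)$ and nonzero tangent
vectors $\xi_\sigma$ at $y_\sigma$, we have
\begin{equation}\label{eq:cocycle}
  \frac{\lambda_v(gy)}{\lambda_v(y)}
  =\prod_\sigma\frac{\|\xi_\sigma\|_v}{\|g\xi_\sigma\|_v}.
\end{equation}
For $v\notin S_0$, in a coordinate for which the metric is standard, and with
the maximum norm,
\begin{equation}\label{eq:lambda}
  \lambda_v(y)=\frac{\prod_\sigma\|\tilde y_\sigma\|_v^2}
  {\max_\mu|P_\mu(\tilde y)|_v^2}.
\end{equation}
So $\lambda_v(y)\ge1$, with equality if and only if $y$ has semistable
reduction. For $v\in S_0$ and the split conic, \eqref{eq:lambda} holds up to a
bounded factor.

\subsection{Measures}\label{sec:measures}

The metrics define measures $\tau_v$ on $X^\sm(K_v)$ and
$\tau_{Y,v}=\prod_i\tau_{i,v}$ on $Y(K_v)$, as in \cite{Peyre}. The invariant
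form defines a Haar measure on $G(K_v)$. Integrating along the fibers of $\pi$
gives
\begin{equation}\label{eq:fibers}
  \int_{Y^\st(K_v)}\phi\lambda_v\dd\tau_{Y,v}
  =\int_{\pi(Y^\st(K_v))}\left(\int_{G(K_v)}\phi(gy_x)\dd g\right)\dd\tau_v(x),
\end{equation}
where $y_x$ is any lift of $x$. Let $\zeta_E=\prod_i\zeta_{E_i}$, and let
$\zeta_{E,v}$ be its Euler factor at $v$, with $\zeta_{E,v}=1$ for archimedean
$v$.

\begin{lemma}\label{lem:densities}
  The measures $\tau_v$ are finite. For $v\notin S_0$, the set
  $\XX^\sm(\OO_v)$ has measure $\zeta_{E,v}(1)(1+O(q_v^{-2}))$, and its
  complement has measure $O(q_v^{-2})$.
\end{lemma}

\begin{proof}
  On the resolution, $\tau_v$ is the measure of a metrized anticanonical bundle
  multiplied by $\|e\|_v^{m-2}$, where $e$ is an equation of the exceptional
  divisor. So it is finite. For $v\notin S_0$, the points reducing into this
  divisor have volume $O(q_v^{-1})$ and satisfy $\|e\|_v\le q_v^{-1}$. This gives
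  the last claim.

  For $C=\PP^1$, the tuples with stable reduction have measure
  $\prod_{w\mid v}(1+q_w^{-1})+O(q_v^{-2})$, where $w$ runs over the places of
  the $E_i$. Since $\PGL_2(\OO_v)$ has volume $1-q_v^{-2}$, the remaining claim
  follows from \eqref{eq:fibers}.
\end{proof}

Hence
\begin{equation*}
  \tau=\Big(\lim_{u\to1}(u-1)^r\zeta_E(u)\Big)\prod_v\zeta_{E,v}(1)^{-1}\tau_v
\end{equation*}
is a finite measure on $X(\Ad)$. For a conic $C$ over $K$, put
$X(\Ad)_C=\prod_v\pi(Y^\circ(K_v))$. The classification of quaternion algebras
over $K$ gives
\begin{equation}\label{eq:partition}
  X(\Ad)^b=\bigsqcup_CX(\Ad)_C.
\end{equation}
By the Hasse principle for conics, $X(\Ad)_C$ is nonempty if and only if every
$E_i$ splits $C$. In that case, $\tau(X(\Ad)_C)>0$ by
Lemma~\ref{lem:densities}. From now on, we consider only conics over $K$ that
are split by every $E_i$.

\section{Parameterization}\label{sec:parameterization}

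Here we relate the rational points with a given conic to an average over
$G(\Ad)/G(K)$. The comparison must be uniform in the conic.

\subsection{Local reduction}

\begin{lemma}\label{lem:local}
  For every place $v$ and every conic over $K_v$, there are a compact set
  $\Omega_v\subset Y^\sst(K_v)$ and a number $c_v>0$ such that
  $\{g\in G(K_v):gy\in\Omega_v\}$ has volume at least $c_v$ for all
  $y\in Y^\circ(K_v)$. For $v\notin S_0$, we have $\lambda_v=1$ on $\Omega_v$,
  and we can take $c_v=1-q_v^{-2}$ for the split conic and $c_v=q_v^{-1}$ for
  the nonsplit conic.
\end{lemma}

\begin{proof}
  A tuple that is not semistable has a unique point of multiplicity greater than
  $m$, which is therefore rational.

  For the nonsplit conic, we can thus take $\Omega_v=Y(K_v)$. Let
  $v\notin S_0$. In the coordinate $z/\sqrt{\varpi_v}$, half of the points reduce
  to $0$ and the others to $\infty$. So $\lambda_v=1$ by \eqref{eq:lambda}.
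  We have $G(K_v)=D^\times/K_v^\times$, where the quaternion algebra $D$ has
  anticommuting generators $\mathbf i,\mathbf j$, with $\mathbf i^2$ a nonsquare
  unit and $\mathbf j^2=\varpi_v$. The lattice in the Lie algebra spanned by
  $\mathbf i,\mathbf j,\mathbf{ij}$ has Gram determinant of valuation $2$, hence
  volume $q_v^{-1}$. The map $\xi\mapsto1+\xi$ embeds it in $G(K_v)$. It preserves
  the measure because the reduced norm of $1+\xi$ is a unit. So $G(K_v)$ has
  volume at least $q_v^{-1}$.

  For the split conic and $v\notin S_0$, let $\Omega_v$ be the set of tuples with
  semistable reduction. It is invariant under $\PGL_2(\OO_v)$. If
  $y\notin\Omega_v$, we may assume that more than $m$ of its points reduce to
  $0$. By \eqref{eq:cocycle}, the map $z\mapsto z/\varpi_v$ then divides
  $\lambda_v(y)$ by at least $q_v^2$. Since $\lambda_v\ge1$, we reach $\Omega_v$
  after finitely many steps.

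  Finally, consider the split conic for $v\in S_0$. The right-hand side of
  \eqref{eq:cocycle} is continuous on all of $Y(K_v)$. If more than $m$ points
  are equal to $0$, then it tends to $0$ for $g\colon z\mapsto z/c$ as $c\to0$.
  So $Y(K_v)\smallsetminus Y^\sst(K_v)$ has an open neighborhood $V$ such that
  each semistable $y\in V$ satisfies $\lambda_v(gy)<\lambda_v(y)/2$ for some $g$.
  On each semistable orbit, $\lambda_v$ has a positive infimum, and a point where
  it is less than twice the infimum lies outside $V$. We take
  $\Omega_v=V'\cdot(Y(K_v)\smallsetminus V)$, for a compact neighborhood $V'$ of
  $1$ in $G(K_v)$.
\end{proof}

\subsection{Passage to the torsors}

Let $C$ be a conic over $K$. Let $\dfr$ be the product of the primes outside
$S_0$ at which $C$ is nonsplit, and let $\delta=\delta_C$ be its norm. Each
$\dfr$ belongs to $O(1)$ conics.

Identify $C_{K_v}$ with one of the metrized conics of
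Section~\ref{sec:metrics}, by an isomorphism that comes from a model for almost
all $v$. For $C=\PP^1$, we use the identity. This gives adelic metrics on the
$Y_i$. Let $\tau_i$ be the resulting Tamagawa measure on $Y_i(\Ad)$, whose
convergence factors come from $\zeta_{E_i}$, and let $\tau_Y=\prod_i\tau_i$.
The product of the local Haar measures is the Tamagawa measure on $G(\Ad)$, and
$[G]:=G(\Ad)/G(K)$ has volume $2$; see \cite{Weil}.

For $g\in G(\Ad)$ and $y=(y_1,\dots,y_r)\in Y(K)$, put
\begin{equation*}
  H_i(g,y_i)=\prod_v\|g_v\eta_i\|_v^{-1},\qquad H(g,y)=\prod_iH_i(g,y_i),
\end{equation*}
where $\eta_i\neq0$ lies in the fiber of $\omega_{Y_i}^{-1}$ at $y_i$. These
heights and the adelic point $gy$ are unchanged if $(g,y)$ is replaced by
$(g\gamma^{-1},\gamma y)$ with $\gamma\in G(K)$. For $y\in Y^\circ(K)$,
\begin{equation}\label{eq:heights}
  H(g,y)=H(\pi(y))\prod_v\lambda_v(g_vy).
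\end{equation}
For bounded Borel functions $f$ on $X(\Ad)$ and $\phi$ on $Y(\Ad)$, let
\begin{equation*}
  N_C(f;B)=\sum_{\substack{x\in U(K),\ b(x)=[C]\\H(x)\le B}}f(x),\qquad
  W(\phi;B)=\int_{[G]}\sum_{\substack{y\in Y^\circ(K)\\H(g,y)\le B}}\phi(gy)\dd g.
\end{equation*}
Since $G(K)$ acts simply transitively on the lifts $y_x$ of $x$, we can unfold:
\begin{equation}\label{eq:unfold}
  W(\phi;B)=\sum_{\substack{x\in U(K)\\b(x)=[C]}}
  \int_{\substack{g\in G(\Ad)\\H(g,y_x)\le B}}\phi(gy_x)\dd g.
\end{equation}

\begin{lemma}\label{lem:majorant}
  Let $\Omega=\prod_v\Omega_v$. There is a constant $c_1$, independent of $C$,
  such that all $f\ge0$ satisfy
  \begin{equation*}
    N_C(f;B)\ll\delta\,W(\one_\Omega\cdot(f\circ\pi);c_1B).
  \end{equation*}
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:local}, the set of $g$ with $gy_x\in\Omega$ has volume
  $\gg\delta^{-1}$. On this set, $H(g,y_x)\le c_1H(x)$ by \eqref{eq:heights}. Now
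  apply \eqref{eq:unfold}.
\end{proof}

\section{The summation for a fixed conic}\label{sec:fixed}

In this section, $C$ is fixed. We first count points on $Y$ for a given $g$,
then integrate over $[G]$, and finally deduce an asymptotic formula for
$N_C(f;B)$.

For $C=\PP^1$ and $t\ge1$, let $a_t\in G(\Ad)$ be the element that is
$z\mapsto t^{-1/d}z$ at the archimedean places and trivial elsewhere. For
nonsplit $C$, we allow only $t=1$ and put $a_1=1$. By reduction theory
\cite{Borel}, there is a compact set $\Ks\subset G(\Ad)$ such that $[G]$ has a
measurable fundamental domain $\Fs$ consisting of elements
\begin{equation}\label{eq:siegel}
  g=\kappa a_t,\qquad\kappa\in\Ks,\quad t\ge1.
\end{equation}
We fix isomorphisms $C_{E_i}\cong\PP^1_{E_i}$, taking the identity if
$C=\PP^1$. In particular, we have points $\infty\in Y_i(K)$.

\subsection{The projective line}

We rely on two known results.
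\begin{enumerate}[label=(\Alph*)]
\item\label{it:schanuel} For any adelic metric on the anticanonical bundle of
  $R_{E_i/K}\PP^1$ and any continuous function $\phi$ on its adelic points, the
  sum of $\phi$ over the rational points of height at most $T$ is
  $T(\frac12\int\phi+o(1))$. The integral is taken with respect to the Tamagawa
  measure. See \cite{Schanuel,Peyre} for $\PP^1$, and \cite{Loughran} for the
  compatibility with Weil restriction.
\item\label{it:sieve} Let $F_1,F_2$ be coprime polynomials over $\ZZ$. Consider
  the integer points in a box centered at $0$, and the proportion of them at
  which $F_1$ and $F_2$ have a common prime factor greater than $p_0$. Its upper
  limit, as all side lengths tend to infinity in any manner, tends to $0$ as
  $p_0\to\infty$. See \cite[Lemma~5.1]{Poonen}.
\end{enumerate}
We also use the following principle for a \emph{change of height}. Suppose that
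a count with height at most $T$ and weight $\phi$ equals
$T(\log T)^k(\int\phi+o(1))$, for all continuous $\phi$. Let $\ell$ be positive
and continuous on the support of $\phi$. Then the count with height at most
$T\ell$ equals $T(\log T)^k(\int\phi\ell+o(1))$. To see this, use a partition
of unity on whose pieces $\ell$ is almost constant.

\begin{lemma}\label{lem:line}
  The following hold uniformly for $g$ as in \eqref{eq:siegel}.
  \begin{enumerate}[label=(\roman*)]
  \item\label{it:line_bound} We have $H_i(g,\infty)\asymp t^{-n_i}$. All other
    $y\in Y_i(K)$ satisfy $H_i(g,y)\gg t^{n_i}$, and $O(T)$ of them satisfy
    $H_i(g,y)\le T$.
  \item\label{it:line_asymptotic} For continuous $\phi$ on $Y_i(\Ad)$, as
    $T/t^{n_i}\to\infty$,
    \begin{equation*}
      \sum_{y\ne\infty,\ H_i(g,y)\le T}\phi(gy)
      =T\Big(\frac12\int\phi\dd\tau_i+o(1)\Big).
    \end{equation*}
  \end{enumerate}
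\end{lemma}

\begin{proof}
  First assume that $\kappa=1$ and that the metric is standard. For $y=(u:w)$,
  \begin{equation*}
    H_i(a_t,y)=t^{n_i}\,\mathfrak N(u\OO_{E_i}+w\OO_{E_i})^{-2}
    \prod_{\nu\mid\infty}\max\{|t^{-1/d}u|_\nu,|w|_\nu\}^2,
  \end{equation*}
  where $\mathfrak N$ is the absolute norm and $\nu$ runs over places of $E_i$.
  Choose integral representatives $\cfr$ of the ideal classes and a fundamental
  domain for the units as in \cite{Schanuel}. Up to roots of unity, the points of
  height at most $T$ then correspond to the pairs $(u,w)$ that generate some
  $\cfr$ and satisfy
  \begin{equation}\label{eq:box}
    (t^{-1/d}u,w)\in R\cdot\mathscr R_\cfr,\qquad R=(T/t^{n_i})^{1/(2dn_i)}.
  \end{equation}
  Here $\mathscr R_\cfr$ is a fixed bounded Jordan measurable set. If $w\ne0$,
  then $R\gg1$, and the number of such pairs is $\ll t^{n_i}R^{2dn_i}=T$. This
  proves \ref{it:line_bound}.

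  For \ref{it:line_asymptotic}, we may assume that $\phi$ is the product of an
  archimedean factor and a locally constant factor. Impose the condition that
  $u,w\in\cfr$ generate $\cfr$ only at the primes above $p\le p_0$, for large
  $p_0$. Then the sum divided by $T$ is a finite combination of Riemann sums of
  mesh $O(1/R)$ over the sets $\mathscr R_\cfr$. It converges as $R\to\infty$,
  uniformly in $t$, to a limit that does not depend on $t$. By \ref{it:sieve},
  applied to the norms of $u$ and $w$, the omitted primes cause an arbitrarily
  small error for large $p_0$. So the original sum divided by $T$ also converges
  uniformly to a limit independent of $t$. Taking $t=1$, we read off the limit
  from \ref{it:schanuel}.

  Passing to the given metric and to a general $\kappa$ multiplies the height by
  a positive continuous function of $(\kappa,a_ty)\in\Ks\times Y_i(\Ad)$. The
  Tamagawa measure is divided by the same function. So the general case follows
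  by a change of height, uniformly in $\kappa$ by compactness.
\end{proof}

\subsection{Products}

For a finite set $S\supset S_0$ containing the primes that divide $\dfr$, let
$\theta_S$ be the characteristic function of the points of $Y(\Ad)$ with stable
reduction at all $v\notin S$. We write $\epsilon_S$ for quantities that tend to
$0$ as $S$ grows.

Let $I$ be either $\{1,\dots,r\}$, or $\{1,\dots,r\}\smallsetminus\{j\}$ with
$n_j=1$. The second case occurs only for $C=\PP^1$. Put $k=|I|$ and
$n_I=\sum_{i\in I}n_i$. Let $\mathscr Y_I(g;T)$ be the set of $y\in Y^\circ(K)$
with
\begin{equation*}
  y_i\ne\infty\ \ (i\in I),\qquad y_j=\infty\ \ (j\notin I),\qquad
  \prod_{i\in I}H_i(g,y_i)\le T.
\end{equation*}

\begin{lemma}\label{lem:product}
  Let $\Lambda=\log(T/t^{n_I})$. The following hold uniformly for $g$ as in
  \eqref{eq:siegel}.
  \begin{enumerate}[label=(\roman*)]
  \item\label{it:product_bound} The set $\mathscr Y_I(g;T)$ is empty unless
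    $T\gg t^{n_I}$, and it has $O(T(1+|\Lambda|)^{k-1})$ elements.
  \item\label{it:product_asymptotic} For continuous $\phi$ on
    $\prod_{i\in I}Y_i(\Ad)$, as $\Lambda\to\infty$,
    \begin{equation*}
      \sum_{y\in\mathscr Y_I(g;T)}\phi(gy)=\frac{T\Lambda^{k-1}}{2^k(k-1)!}
      \Big(\int\phi\prod_{i\in I}\dd\tau_i+o(1)\Big).
    \end{equation*}
  \item\label{it:product_sieve} As $\Lambda\to\infty$, at most
    $(\epsilon_S+o(1))T\Lambda^{k-1}$ elements of $\mathscr Y_I(g;T)$ satisfy
    $\theta_S(gy)=0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Divide the heights into ranges $T_i/2<H_i\le T_i$ with $T_i=2^{l_i}t^{n_i}$
  and $l_i\in\ZZ$. By Lemma~\ref{lem:line}\ref{it:line_bound}, the $l_i$ are
  bounded below, and each range contains $O(\prod_iT_i)$ points. Summing over
  $\prod_iT_i\le2^kT$ gives \ref{it:product_bound}. It also shows that the ranges
  with $\min_il_i$ below a fixed bound contribute $o(T\Lambda^{k-1})$.

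  For \ref{it:product_asymptotic}, we first omit the condition $y\in Y^\circ$. We
  may assume that $\phi=\prod_i\phi_i$ with $\phi_i\ge0$. Place the mass
  $t^{-n_i}\phi_i(gy_i)$ at $t^{-n_i}H_i(g,y_i)$, for each $y_i\ne\infty$. By
  Lemma~\ref{lem:line}, this measure is supported away from $0$, and its mass on
  $(0,u]$ is both $O(u)$ and $u(\frac12\int\phi_i\dd\tau_i+o(1))$, uniformly in
  $g$. Partial summation and induction on $k$ give the stated formula for the
  multiplicative convolution of these measures. The tuples outside $Y^\circ$ form
  a $G(\Ad)$-invariant closed null set, also when one coordinate is fixed. By the
  formula just proved, they are negligible.

  For \ref{it:product_sieve}, take $S$ so large that $g_v$ is integral for all
  $v\notin S$. Then $\theta_S(gy)=\theta_S(y)$. The tuples that are not stable have
  codimension $m-1\ge2$ in $\prod_{i\in I}Y_i$, also when $y_j=\infty$ is fixed.
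  Hence their homogeneous coordinates $(u_i,w_i)_{i\in I}$ are zeros of two
  coprime polynomials over $K$. Taking norms to $\QQ$ gives coprime polynomials
  $F_1,F_2$ over $\ZZ$ in the coordinates of the $u_i,w_i$ with respect to
  integral bases. If $S$ is large and $y$ does not have stable reduction at
  $v\notin S$, then the prime below $v$ divides the values of $F_1$ and $F_2$.
  We apply \ref{it:sieve} to the boxes given by \eqref{eq:box}, in each dyadic
  range where all $l_i$ are large, and sum as in \ref{it:product_bound}.
\end{proof}

\subsection{The average over the group}

\begin{prop}\label{prop:average}
  For continuous $\phi$ on $Y(\Ad)$, as $B\to\infty$,
  \begin{equation*}
    W(\phi;B)=c_0\Ls(B)\Big(\int\phi\dd\tau_Y+o(1)\Big),\qquad
    W(1-\theta_S;B)\le(\epsilon_S+o(1))\Ls(B).
  \end{equation*}
\end{prop}

\begin{proof}
  We may assume that $\phi=\prod_i\phi_i$ with positive $\phi_i$. We integrate
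  over $\Fs$, and begin with the $y$ that have no component $\infty$. By
  Lemma~\ref{lem:product}, their number is $O(\Ls(B))$ uniformly in $g$. Since
  $\Fs$ has volume $2$, dominated convergence shows that they contribute
  \begin{equation}\label{eq:body}
    \frac{\Ls(B)}{2^{r-1}(r-1)!}\Big(\int\phi\dd\tau_Y+o(1)\Big).
  \end{equation}
  If $C$ is nonsplit, then $s=0$ and $t=1$, and the other $y$ contribute
  $o(\Ls(B))$ by Lemma~\ref{lem:line}\ref{it:line_bound}.

  Let $C=\PP^1$. The points of a tuple in $Y^\circ$ are distinct. So each
  remaining $y$ has $y_j=\infty$ for exactly one $j$, and $n_j=1$. Fix such a $j$,
  and put $h(g)=H_j(g,\infty)\asymp1/t$. We claim that
  \begin{equation}\label{eq:mean}
    J(T):=\int_{[G]}\sum_{\substack{y\in\PP^1(K)\\H_j(g,y)\le T}}\phi_j(gy)\dd g
    =T\int\phi_j\dd\tau_j\qquad(T>0).
  \end{equation}
  Indeed, $J(T)$ unfolds to the integral of $\phi_j(g\infty)$ over the subset
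  $h(g)\le T$ of $G(\Ad)/P(K)$, where $P$ is the stabilizer of $\infty$. The
  integrand is right invariant under the adelic unipotent radical of $P$. Right
  translation by $a_u$ fixes $g\infty$ and divides $h$ by $u$. On the quotient by
  that radical, it multiplies the measure by a fixed power of $u$. So $J(T)$ is a
  constant times a power of $T$. As $T\to\infty$, Lemma~\ref{lem:line} and
  dominated convergence give $J(T)\sim T\int\phi_j\dd\tau_j$. This proves
  \eqref{eq:mean}.

  By Lemma~\ref{lem:line}\ref{it:line_bound}, there is $h_0>0$ such that only
  $y=\infty$ occurs in \eqref{eq:mean} for $g\in\Fs$ and $T\le h_0$. Therefore,
  on $(0,h_0]$, the image of $\phi_j(g\infty)\dd g$ under $h\colon\Fs\to\RR$ is
  $\int\phi_j\dd\tau_j$ times the Lebesgue measure.

  We apply Lemma~\ref{lem:product} with $k=r-1$ and $T=B/h$. Then
  $\Lambda=\log(Bh^{n-2})+O(1)$. The range $h>h_0$ and any range where $\Lambda$
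  is bounded contribute $o(\Ls(B))$. So the contribution of $y_j=\infty$ is
  asymptotic to
  \begin{equation*}
    \frac{B\int\phi\dd\tau_Y}{2^{r-1}(r-2)!}
    \int_{B^{-1/(n-2)}}^{h_0}\big(\log(Bh^{n-2})\big)^{r-2}\,\frac{\dd h}{h}
    \sim\frac{\Ls(B)\int\phi\dd\tau_Y}{2^{r-1}(r-1)!\,(n-2)}.
  \end{equation*}
  Adding these $s$ terms to \eqref{eq:body} gives the first formula. The second
  follows from the same decomposition, with
  Lemma~\ref{lem:product}\ref{it:product_sieve} in place of
  Lemma~\ref{lem:product}\ref{it:product_asymptotic}.
\end{proof}

\subsection{Return to the quotient}

\begin{prop}\label{prop:fixed}
  For continuous $f$ on $X(\Ad)$, as $B\to\infty$,
  \begin{equation*}
    N_C(f;B)=c_0\Ls(B)\Big(\int_{X(\Ad)_C}f\dd\tau+o(1)\Big).
  \end{equation*}
\end{prop}

\begin{proof}
  By uniform approximation, we may assume that $f$ depends only on the places in
  a finite set $S$, which we are free to enlarge. Let $K_S=\prod_{v\in S}K_v$ and
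  $\lambda_S=\prod_{v\in S}\lambda_v$. Let $\vartheta_S$ be the characteristic
  function of the $x\in X(\Ad)$ with $x_v\in\XX^\sm(\OO_v)$ for all $v\notin S$.
  Let $\chi\colon X(K_S)\to[0,1]$ be continuous with compact support in the open
  set $\pi(Y^\circ(K_S))$.

  Since $Y^\circ(K_S)$ is a principal $G(K_S)$-bundle over this set, there is a
  continuous function $\phi$ with compact support in $Y^\circ(K_S)$ such that
  \begin{equation*}
    \int_{G(K_S)}\phi(gy)\dd g=(f\chi)(\pi(y)).
  \end{equation*}
  We claim that
  \begin{equation}\label{eq:exact}
    \int_{[G]}\sum_{\substack{y\in Y^\circ(K)\\H(g,y)\le B\lambda_S(gy)}}
    (\phi\theta_S)(gy)\dd g
    =c_0\Ls(B)\Big(\int\phi\theta_S\lambda_S\dd\tau_Y+o(1)\Big).
  \end{equation}
  If stable reduction is imposed only at the places in $S'\smallsetminus S$, for a
  finite set $S'$, this follows from the first part of
  Proposition~\ref{prop:average} by a change of height. By the second part, the
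  places outside $S'$ cause an error $O((\epsilon_{S'}+o(1))\Ls(B))$. Letting $S'$
  grow proves the claim.

  Put $V_S=\prod_{v\notin S}(1-q_v^{-2})$. If $\theta_S(gy)=1$, then the height
  condition in \eqref{eq:exact} means $H(\pi(y))\le B$, by \eqref{eq:heights}. So
  the left-hand side unfolds to $V_SN_C(f\chi\vartheta_S;B)$. By
  \eqref{eq:fibers}, the integral on the right is
  $V_S\int_{X(\Ad)_C}f\chi\vartheta_S\dd\tau$. This proves the assertion for
  $f\chi\vartheta_S$.

  It remains to remove $\vartheta_S$ and $\chi$. By Lemma~\ref{lem:majorant} and
  Proposition~\ref{prop:average},
  \begin{equation*}
    \limsup_{B\to\infty}\frac{N_C(1-\vartheta_S;B)}{\Ls(B)}\ll\epsilon_S,\qquad
    \limsup_{B\to\infty}\frac{N_C(1-\chi;B)}{\Ls(B)}
    \ll\int_\Omega(1-\chi\circ\pi)\dd\tau_Y.
  \end{equation*}
  For the second bound, note that $\one_\Omega\cdot(1-\chi\circ\pi)$ is upper
  semicontinuous, hence a decreasing limit of continuous functions. We first
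  choose $S$ large, and then let $\chi$ increase to $1$ on $\pi(Y^\circ(K_S))$.
  Both bounds become arbitrarily small. So does
  $\int_{X(\Ad)_C}(1-\chi\vartheta_S)\dd\tau$, by Lemma~\ref{lem:densities}.
\end{proof}

\section{The summation over the conics}\label{sec:conics}

We now show that the conics with large $\delta$ contribute little. Throughout,
$C$ is nonsplit, so every $n_i=2m_i$ is even. All implied constants are
independent of $C$.

\subsection{Bounds for a fixed $g$}

\begin{lemma}\label{lem:pointwise}
  For all $g\in G(\Ad)$ and $T>0$,
  \begin{equation*}
    |\{y\in Y_i(K):H_i(g,y)\le T\}|\ll\delta^\epsilon(1+T\delta^{-m_i}).
  \end{equation*}
\end{lemma}

\begin{proof}
  Consider the standard height on $\PP^1(E_i)$, twisted by an arbitrary element
  of $\PGL_2(\Ad_{E_i})$. It is at most $T$ at only $O(1+T)$ points, uniformly in
  the twist. This follows from reduction theory and
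  Lemma~\ref{lem:line}\ref{it:line_bound}, both applied over $E_i$.

  Identify $C_{E_i}$ with $\PP^1_{E_i}$. At the places not dividing $\dfr$, the
  metric defining $H_i(g,\cdot)$ is a translate of the standard metric, up to a
  bounded factor at the places above $S_0$. Let $v\mid\dfr$. On points of type I,
  the metric \eqref{eq:metric} is $q_v^{-1/2}$ times the standard metric for $z$.
  On points of type II, it is $q_v^{-1/2}$ times the standard metric for
  $z/\varpi_v$.

  Fix the type of $g_vy$ at each place of $E_i$ above $\dfr$. There are
  $O(\delta^\epsilon)$ possibilities. For each of them, $H_i(g,y)$ is
  $\delta^{m_i}$ times a twisted standard height, up to a bounded factor. The
  result follows.
\end{proof}

\begin{lemma}\label{lem:discriminant}
  Let $\emptyset\ne I\subset\{1,\dots,r\}$ and $k=\sum_{i\in I}m_i$. Let
  $y\in\prod_{i\in I}Y_i(K)$ consist of $2k$ distinct points, and let
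  $g\in G(\Ad)$. Let $\mathscr P$ be the set of $v\notin S_0$ with $v\nmid\dfr$ at
  which all points of $g_vy$ have the same reduction. Then
  \begin{equation*}
    \prod_{i\in I}H_i(g,y_i)\gg\delta^{k(k-1)/(2k-1)}\prod_{v\in\mathscr P}q_v^{2k}.
  \end{equation*}
\end{lemma}

\begin{proof}
  The section $\Delta=(z-z')^2\,\partial_z\otimes\partial_{z'}$ on
  $\PP^1\times\PP^1$ is $\PGL_2$-invariant, so it is defined on $C\times C$. Its
  product over all unordered pairs of our $2k$ indices is a $G$-invariant section
  $D$, defined over $K$, of the $(2k-1)$-th power of the anticanonical bundle.
  Since $D(y)\ne0$,
  \begin{equation*}
    \prod_{i\in I}H_i(g,y_i)^{2k-1}=\prod_v\|D(g_vy)\|_v^{-1}.
  \end{equation*}
  We have $\|\Delta\|_v\le1$ for $v\notin S_0$ and $\|\Delta\|_v\ll1$ for
  $v\in S_0$. For $v\in\mathscr P$, all $k(2k-1)$ pairs satisfy
  $\|\Delta\|_v\le q_v^{-2}$. For $v\mid\dfr$, there are $k(k-1)$ pairs of points
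  of equal type, and they satisfy $\|\Delta\|_v\le q_v^{-1}$ by
  \eqref{eq:metric}.
\end{proof}

\subsection{Hecke correspondences}

For $T<\delta^{m_i}$, Lemma~\ref{lem:pointwise} gives only
$O(\delta^\epsilon)$. The next lemma improves this on average over $g$. Let
$Y_i^\circ\subset Y_i$ be the locus where the $n_i$ points are distinct, and put
\begin{equation*}
  A_i(T)=\int_{[G]}|\{y\in Y_i^\circ(K):H_i(g,y)\le T\}|\dd g.
\end{equation*}

\begin{lemma}\label{lem:hecke}
  For $T\le\delta^{m_i}$, we have $A_i(T)\ll\delta^{\epsilon-1}T^{1/m_i}$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:discriminant}, we may assume $T\gg1$. Put
  $Q=(\delta^{m_i}/T)^{1/n_i}$, so that $1\le Q\ll\delta^{1/2}$. We must show
  $A_i(T)\ll\delta^\epsilon Q^{-2}$. By Lemma~\ref{lem:pointwise}, we may assume
  that $Q$ exceeds a large multiple of $\log3\delta$. By the prime ideal theorem,
  there are then $\gg Q/\log Q$ places $v\notin S_0$ with $v\nmid\dfr$ and
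  $Q<q_v\le2Q$. Let $v$ be one of them.

  We regard $A_i(T)$ as the measure of a set of pairs $(g,y)$ in
  $(G(\Ad)\times Y_i^\circ(K))/G(K)$. Left multiplication on $g$ preserves this
  measure. Let $p\in\PP^1(\FF_v)$. Among the pairs with $H_i(g,y)\le T$, let
  $A'_v(T)$ be the measure of those for which no point of $g_vy$ reduces to $p$.
  Let $A''_v(T)$ be the measure of those for which all points reduce to $p$.
  Neither depends on $p$, because $\PGL_2(\OO_v)$ preserves heights and acts
  transitively on $\PP^1(\FF_v)$.

  Every pair avoids at least $q_v+1-n_i$ values of $p$. Hence
  \begin{equation*}
    (q_v+1-n_i)A_i(T)\le(q_v+1)A'_v(T).
  \end{equation*}
  Suppose that no point of $g_vy$ reduces to $\infty$. Multiply $g_v$ on the left
  by $z\mapsto\varpi_vz$. Afterwards, all points reduce to $0$, and the height has
  been multiplied by $q_v^{n_i}$. Therefore,
  \begin{equation*}
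    A'_v(T)\le A''_v(q_v^{n_i}T)\le A''_v(2^{n_i}\delta^{m_i}).
  \end{equation*}
  By Lemma~\ref{lem:discriminant}, a pair of height at most $2^{n_i}\delta^{m_i}$
  has all its points reducing to $p$ for only $O(\log3\delta)$ choices of $(v,p)$.
  Summing over $v$ and using Lemma~\ref{lem:pointwise}, we obtain
  \begin{equation*}
    \frac{Q^2}{\log Q}A_i(T)\ll\sum_v(q_v+1)A''_v(2^{n_i}\delta^{m_i})
    \ll(\log3\delta)A_i(2^{n_i}\delta^{m_i})\ll\delta^\epsilon.\qedhere
  \end{equation*}
\end{proof}

\begin{prop}\label{prop:uniform}
  For $n\ge8$, we have $N_C(1;B)\ll\delta^{-5/4}\Ls(B)$. For $n=6$, we have
  \begin{equation*}
    N_C(1;B)\ll\delta^{-5/4}\Ls(B)+\delta^\epsilon B^{1/3}.
  \end{equation*}
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:majorant}, it is enough to bound $\delta W(1;c_1B)$. We divide
  the heights into ranges $T_i/2<H_i\le T_i$, where the $T_i$ are powers of $2$.
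  We have $T_i\gg1$ by Lemma~\ref{lem:discriminant}, and $T:=\prod_iT_i\ll B$. The
  sum of $T$ over all ranges is $O(\Ls(B))$. Given a nonempty range, put
  \begin{equation*}
    I=\{i:T_i<\delta^{m_i}\},\qquad k=\sum_{i\in I}m_i,\qquad T_I=\prod_{i\in I}T_i.
  \end{equation*}
  If $I$ is empty, the range contributes
  $\ll\delta^{1-m+\epsilon}T\le\delta^{-2+\epsilon}T$ by
  Lemma~\ref{lem:pointwise}.

  Otherwise, choose $j\in I$ with $T_j^{1/m_j}$ minimal, so that
  $T_j^{1/m_j}\le T_I^{1/k}$. We apply Lemma~\ref{lem:pointwise} to all $i\ne j$,
  and then Lemma~\ref{lem:hecke} to $j$. The range contributes
  \begin{equation}\label{eq:range}
    \ll\delta^\epsilon\,T_I^{1/k}\cdot\frac{T}{T_I}\,\delta^{-(m-k)}.
  \end{equation}
  Lemma~\ref{lem:discriminant} gives $T_I\gg\delta^{k(k-1)/(2k-1)}$. So
  \eqref{eq:range} is $\ll T\delta^{\epsilon-e}$, where
  \begin{equation*}
    e=m-k+\frac{(k-1)^2}{2k-1}.
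  \end{equation*}
  We have $e\ge2$ if $k\le m-2$, and $e\ge4/3$ if $k=m-1$, and $e\ge9/7$ if
  $k=m\ge4$. All these exponents exceed $5/4$.

  Only the case $k=m=3$ remains. Here \eqref{eq:range} is
  $\ll\delta^\epsilon B^{1/3}$. There are $O((\log3\delta)^r)$ such ranges,
  because $1\ll T_i<\delta^{m_i}$ for all $i$.
\end{proof}

\subsection{Large discriminants on the Segre cubic}

Let $n=6$, so that $X\subset\PP^4_K$ is a cubic threefold. The lines on the
Segre cubic are classically known \cite{Dolgachev}. We include a proof of what
we need.

\begin{lemma}\label{lem:lines}
  If $s=0$, then no line on $X$ that is defined over $K$ meets $U(K)$.
\end{lemma}

\begin{proof}
  Let $x\in U(K)$. The $P_\mu$ are linear in each $\tilde y_\sigma$. So moving the
  point $y_\sigma$ alone traces a line $L_\sigma\subset X_{\Kbar}$ through $x$.
  These six lines are distinct, as a cross ratio involving $\sigma$ but not
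  $\sigma'$ varies on $L_\sigma$ and is constant on $L_{\sigma'}$. The Galois group
  permutes them as it permutes $\Sigma$, so it fixes none of them. It is therefore
  enough to show that at most six lines on $X_{\Kbar}$ pass through $x$.

  Put one point at $\infty$ and the others at $z_1,\dots,z_5$. This identifies
  $U_{\Kbar}$ with the complement of the ten planes $z_i=z_j$ in
  $\PP^3=\PP(\Kbar^5/\Kbar(1,\dots,1))$. The unit vectors give five points
  $p_1,\dots,p_5$ in general position, and each of the planes is spanned by three
  of them. The $P_\mu$ span the quadrics through $p_1,\dots,p_5$.

  A line through $x$ thus corresponds to an irreducible curve of some degree $e$,
  with multiplicities $\mu_i$ at $p_i$, such that $2e-\sum_i\mu_i=1$. The curve
  lies in none of the ten planes, so any three $\mu_i$ have sum at most $e$. Adding
  these ten inequalities gives $6(2e-1)\le10e$, that is, $e\le3$.

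  If $e=1$, the curve is one of the five lines joining $x$ to a point $p_i$. If
  $e=2$, then $\sum_i\mu_i=3$, which violates one of the inequalities. If $e=3$,
  all ten inequalities are equalities, so every $\mu_i$ is $1$. The curve is then
  the unique twisted cubic through $x,p_1,\dots,p_5$.
\end{proof}

\begin{prop}\label{prop:large}
  For $n=6$ and $Z\ge1$, the sum over nonsplit conics satisfies
  \begin{equation*}
    \sum_{C:\ \delta_C>Z}N_C(1;B)\ll B^\epsilon\big(B^{5/6}+B^{9/4}Z^{-2}\big).
  \end{equation*}
\end{prop}

\begin{proof}
  Suppose that $N_C(1;B)\ne0$. Then $s=0$, and $\delta\ll B^{5/6}$ by
  Lemmas~\ref{lem:majorant} and~\ref{lem:discriminant}. Let
  $Q=c\max\{B^{3/4}/\delta,\log B\}$, for a large constant $c$. Choose a place
  $v_0\notin S_0$ with $v_0\nmid\dfr$ and $Q<q_{v_0}\le2Q$.

  Divide the points counted by $N_C(1;B)$ into classes according to their
  reductions at $v_0$ and at all $v\mid\dfr$. There are $O(Q^3)$ possible
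  reductions at $v_0$. By \eqref{eq:reduction}, there are at most ten at each
  $v\mid\dfr$. So there are $O(B^\epsilon Q^3)$ classes.

  Consider three points in one class. Their Weil heights are $O(B^{1/2})$. At
  $v_0$ and at each $v\mid\dfr$, the $3\times3$ minors formed from primitive local
  coordinate vectors are divisible by the square of the uniformizer. If the three
  points are not collinear, the product formula applied to a nonzero minor gives
  $(\delta q_{v_0})^2\ll B^{3/2}$. This is impossible for large $c$.

  Hence a class with at least two points lies on a line defined over $K$. By
  Lemma~\ref{lem:lines}, this line is not contained in $X$, so the class has at most
  three points. We obtain
  \begin{equation*}
    N_C(1;B)\ll B^\epsilon(1+B^{9/4}\delta^{-3}).
  \end{equation*}
  There are $O(u)$ conics with $\delta\le u$. Summing over $Z<\delta\ll B^{5/6}$
  gives the result.
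\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We claim that, for all $Z\ge1$,
  \begin{equation}\label{eq:tail}
    \sum_{C:\ \delta_C>Z}N_C(1;B)\ll Z^{-1/4}\Ls(B)+B^{35/36+\epsilon}.
  \end{equation}
  For $n\ge8$, this follows from Proposition~\ref{prop:uniform}. For $n=6$, we use
  Proposition~\ref{prop:uniform} if $\delta\le B^{23/36}$, and
  Proposition~\ref{prop:large} otherwise. Note that
  \begin{equation*}
    \frac{23}{36}+\frac13=\frac94-2\cdot\frac{23}{36}=\frac{35}{36}.
  \end{equation*}

  The sum in the theorem is $\sum_CN_C(f;B)$. We apply
  Proposition~\ref{prop:fixed} to the finitely many conics with $\delta_C\le Z$,
  and \eqref{eq:tail} to the others. Letting first $B$ and then $Z$ tend to
  infinity gives
  \begin{equation*}
    \lim_{B\to\infty}\frac1{\Ls(B)}\sum_CN_C(f;B)
    =c_0\sum_C\int_{X(\Ad)_C}f\dd\tau=c_0\int_{X(\Ad)^b}f\dd\tau,
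  \end{equation*}
  by \eqref{eq:partition}. Finally,
  $\tau(X(\Ad)^b)\ge\tau(X(\Ad)_{\PP^1})>0$.
\end{proof}

\section{The leading constant}\label{sec:constant}

We compare Theorem~\ref{thm:main} with the conjectural formula. On the
resolution of $X$, the adjoint divisor is a positive multiple of the exceptional
divisor. So it is rigid, and its complement is $X^\sm$. We use the prediction of
\cite{Peyre,BT}, with the Brauer group of this complement taken into account as
in \cite[\S8]{CLTT} and \cite{LS}. It reads
\begin{equation*}
  c_{X,H}=\alpha\,\beta\,\tau(X(\Ad)^{\Br}).
\end{equation*}
Here $X(\Ad)^{\Br}$ is the set of adelic points of $X^\sm$ that are orthogonal
to $\Br(X^\sm)$, and
\begin{equation*}
  \alpha=\frac1{(\rho-1)!}\int_{\Eff^\vee}e^{-\langle-K_X,t\rangle}\dd t,\qquad
  \beta=|\Br(X^\sm)/\Br K|.
\end{equation*}
The cone $\Eff^\vee$ is dual to the effective cone of $X^\sm$, and $\dd t$ is
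normalized by the dual lattice of $\Pic(X^\sm)$.

By \eqref{eq:pic}, the Artin $L$-function of $\Pic(X^\sm_{\Kbar})$ is
$\zeta_E$. So $\rho=r$, and our measure $\tau$ has the prescribed convergence
factors. Since $X^\sm$ has a rational point and only constant invertible
functions over $\Kbar$,
\begin{equation*}
  \Pic(X^\sm)=\Big\{a\in\ZZ^r:\sum_in_ia_i\text{ is even}\Big\}.
\end{equation*}
Let $\iota\in\{1,2\}$ be its index in $\ZZ^r$. Thus $\iota=1$ if and only if all
$n_i$ are even.

\subsection{The effective cone}

\begin{lemma}\label{lem:alpha}
  We have $\alpha=\iota c_0/2$.
\end{lemma}

\begin{proof}
  By the Clebsch--Gordan rule, a class $(a_\sigma)$ in \eqref{eq:pic} is effective
  if and only if $0\le2a_\sigma\le\sum_{\sigma'}a_{\sigma'}$ for all $\sigma$.
  Hence $\Eff\subset\RR^r$ is given by $a_i\ge0$ for all $i$ and
  $2a_j\le\sum_in_ia_i$ for all $j$ with $n_j=1$. Its dual is generated by the unit
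  vectors $e_i$ and the $s$ vectors $f_j=(n_1,\dots,n_r)-2e_j$.

  The vectors $f_j+f_{j'}$ for $j\ne j'$ are nonnegative, and $f_j+e_j$ is a
  nonnegative combination of the $e_i$ with $i\ne j$. So $\Eff^\vee$ is the union
  of the positive orthant and the $s$ unimodular cones spanned by $f_j$ and the
  $e_i$ with $i\ne j$. Their interiors are disjoint. The anticanonical class takes
  the value $2$ on $e_i$ and $2(n-2)$ on $f_j$. Since $\dd t$ is $\iota$ times the
  Lebesgue measure,
  \begin{equation*}
    \alpha=\frac{\iota}{2^r(r-1)!}\left(1+\frac s{n-2}\right).\qedhere
  \end{equation*}
\end{proof}

\subsection{The Brauer group}

\begin{lemma}\label{lem:beta}
  The group $\Br(X^\sm)/\Br K$ is generated by $b$, and $\beta=2/\iota$.
\end{lemma}

\begin{proof}
  Take $C=\PP^1$. Over $\Kbar$, the torsor $Y^\st\to X^\sm$ has a rational section.
  So $\Br(X^\sm_{\Kbar})$ embeds in $\Br(Y^\st_{\Kbar})$, which vanishes by purity.
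  By the Hochschild--Serre spectral sequence, $\Br(X^\sm)/\Br K$ embeds in
  $H^1(K,\Pic X^\sm_{\Kbar})$. The exact sequence
  \begin{equation*}
    0\to\Pic(X^\sm_{\Kbar})\to\ZZ^\Sigma\to\ZZ/2\ZZ\to0
  \end{equation*}
  shows that this group has order $2/\iota$; compare \cite[\S2]{HTZ}.

  It remains to show that $\iota=2$ if $b$ is constant. As $b$ vanishes on
  $\pi(Y^\circ(K))$, it is then zero. So the conic bundle is the projectivization
  of a vector bundle of rank $2$ on $X^\sm$. The pullback of this bundle to
  $Y^\st$ is $\mathcal M\otimes K^2$, where $\mathcal M$ is an $\SL_2$-linearized
  line bundle over $K$ on which $-1$ acts nontrivially. The total degree of
  $\mathcal M$ is therefore odd. Its multidegree is constant on Galois orbits, so
  some $n_i$ is odd.
\end{proof}

By Lemmas~\ref{lem:alpha} and~\ref{lem:beta}, we have $\alpha\beta=c_0$. By
Lemmas~\ref{lem:densities} and~\ref{lem:beta}, the sets $X(\Ad)^{\Br}$ and
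$X(\Ad)^b$ differ by a null set. Hence the constant in Theorem~\ref{thm:main} is
$c_{X,H}$.

\begin{remark}
  By Proposition~\ref{prop:fixed}, the points with conic $C$ make up the proportion
  $\tau(X(\Ad)_C)/\tau(X(\Ad)^b)$ of $U(K)$. This is positive for every conic that
  is split by all $E_i$.

  Suppose that some element of the Galois group of $E$ has only cycles of even
  length. By Chebotarev's theorem, $b$ then takes both possible values on $U(K_v)$
  for infinitely many $v$, and infinitely many conics occur. Changing the component
  at one such place shows that $X(\Ad)^b$ is dense in $\prod_vX^\sm(K_v)$ for the
  product topology, but does not have full measure. In this case, one cannot
  replace $X(\Ad)^b$ in the constant by the closure of $U(K)$ in $X(\Ad)$.
\end{remark}

\end{document}
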